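\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\on}[1]{\langle #1\rangle}

\title{Definable Planar Decompositions for Graphs\\ with an Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The proof of Courcelle's Conjecture by Boja\'nczyk and Pilipczuk shows that a graph of bounded treewidth and a suitable labeled tree can be defined from each other in monadic second order logic. Among minor-closed classes, this covers exactly those that exclude a planar graph. We prove the corresponding theorem for every excluded minor $H$, with planar graphs in place of trees. It rests on a new structure theorem: for every $H$-minor-free graph there is a planar graph on the same vertices such that each of the two is a rooted minor of the other, up to a congestion that depends only on $H$. A subgraph-closed class has such planar counterparts if and only if it excludes a minor.
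\end{abstract}

\section{Introduction}

Courcelle \cite{Cou90} proved that every graph property definable in counting monadic second order logic (CMSOL) is recognized by a tree automaton on tree decompositions of bounded width, and he conjectured the converse. Progress on the conjecture came from decompositions that can be defined inside the graph. Jaffke and Bodlaender \cite{JB15} constructed them for $k$-outerplanar graphs. Boja\'nczyk and Pilipczuk \cite{BP16} constructed them for all graphs of bounded treewidth, which settled the conjecture. The same was achieved for bounded linear cliquewidth \cite{BGP21} and, very recently, by Siebertz \cite{Sie26} for bounded cliquewidth. Each of these theorems says that a graph and some labeled tree are definable from one another in monadic second order logic (MSOL); see \cite{Boj23} for this point of view.

A minor-closed class has bounded treewidth exactly when it excludes a planar graph \cite{RS86}. For the other minor-closed classes trees cannot play this role, and the literal statement of the conjecture is false, since every set of square grids is recognizable \cite{Cou90}. It remains to ask which objects replace the trees. The Graph Minor Structure Theorem \cite{RS03} suggests a complicated answer, involving surfaces, vortices, apices and clique-sums. We show that all four can be eliminated. For every graph $H$ there is a constant $c$ for which the following hold.
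\begin{enumerate}[label=(\Alph*)]
\item For every $H$-minor-free graph $G$ there is a \emph{planar} graph $P$ on the same vertex set such that $G$ is a minor of $P$ and $P$ is a minor of $G$, where every branch set contains the vertex it represents and up to $c$ branch sets may share a vertex (Theorem~\ref{thmStructure}).
\item One MSOL transduction turns every $H$-minor-free graph into a labeled planar graph from which a fixed MSOL interpretation recovers it (Theorem~\ref{thmEncode}). Hence a property of $H$-minor-free graphs is CMSOL-definable if and only if it is CMSOL-definable on their planar decompositions (Theorem~\ref{thmMain}).
\end{enumerate}
With forests in place of planar graphs and bounded treewidth in place of an excluded minor, (B) is the theorem of \cite{BP16}. Statement (A) characterizes the exclusion of a minor among subgraph-closed classes. It also implies that every system of paths in $G$ can be rerouted in $P$ between the same endpoints, and conversely, while the vertex congestion grows by a factor of at most $c$.

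The closest earlier result is due to Wood and Telle \cite{WT07}. Using the graph decompositions of Diestel and K\"uhn \cite{DK05}, they proved that every $H$-minor-free graph has a decomposition of bounded width indexed by a planar graph of linear size. This is, in essence, one of the two directions of (A). Their planar graph may contain connections that $G$ lacks, and then it cannot be defined in $G$. So (A) relates to their theorem as \cite{BP16} relates to the mere existence of tree decompositions. Logical studies of classes of unbounded treewidth include the definable decompositions of planar graphs into 3-connected pieces in \cite{EFG16}, and a recent reduction from minor-free graphs to subcubic minor-free graphs in \cite{MOS26}. For distances instead of congestion, graphs on surfaces can be reduced to random planar graphs \cite{Sid10}.

Our treatment of clique-sums follows the strategy of \cite{BP16}, which Geniet and Giocanti \cite{GG26} extended to large bags in their work on cycle bases. Results on bounded pathwidth related to Lemma~\ref{lemPath} appear in \cite{BP16,BJM26,MMY26}. We give complete proofs of the versions we need.

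Section~\ref{secPrel} contains the definitions and the results we quote. Section~\ref{secMain} removes apices, clique-sums, surfaces and vortices in turn and then derives (B). Section~\ref{secConc} lists open questions.

\section{Preliminaries}\label{secPrel}

\subsection{Graphs and Tree Decompositions}

Graphs are finite and simple, except for the radial graphs of Section~\ref{secSurf}. A vertex set $C$ is \emph{connected} if it is nonempty and induces a connected subgraph. We write $N(C)$ for the set of its neighbors outside $C$. Two vertex sets \emph{touch} if they intersect or are joined by an edge. The \emph{congestion} of a family of vertex sets or paths is the largest number of members, counted with multiplicity, that contain one vertex. A \emph{separation} of $G$ is a pair $(U,U')$ with $U\cup U'=V(G)$ and no edge between $U\setminus U'$ and $U'\setminus U$. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors.

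For $S\subseteq V(G)$, let $G\on S$ be the graph on $S$ in which two vertices are adjacent if $G$ has a path between them with no inner vertex in $S$. In a tree decomposition with bags $X_t$, the \emph{adhesion sets} are the intersections of adjacent bags, and the \emph{adhesion} is their maximum size. The \emph{torso} of $t$ is $G[X_t]$ with every adhesion set at $t$ turned into a clique.

\begin{definition}[Almost Embeddable]
A graph is \emph{$k$-almost embeddable} if, after deleting at most $k$ vertices (the \emph{apices}), it has the form $G_0\cup G_1\cup\dots\cup G_r$ with $r\le k$, where the following hold.
\begin{enumerate}[label=(\roman*)]
\item $G_0$ is embedded in a surface of Euler genus at most $k$, and the \emph{vortices} $G_1,\dots,G_r$ are pairwise disjoint.
\item There are disjoint closed discs $\Delta_1,\dots,\Delta_r$ such that $\Delta_i$ meets $G_0$ exactly in the vertices of $G_0\cap G_i$, and these lie on its boundary.
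\item $G_i$ has a path decomposition of width at most $k$ with one bag for each of these vertices, whose $j$-th bag contains the $j$-th vertex along the boundary.
\end{enumerate}
\end{definition}

This class is closed under deleting edges. Its members have degeneracy, and hence clique size, bounded in terms of $k$.

\begin{theorem}[\cite{RS03}]\label{thmGMST}
For every graph $H$ there is a $k$ such that every $H$-minor-free graph has a tree decomposition whose torsos are $k$-almost embeddable.
\end{theorem}

We use three further known facts. A graph of average degree at least $4\kappa$ has a $\kappa$-connected subgraph \cite{Mad72}. A $10s$-connected graph is \emph{$s$-linked}, that is, any $s$ disjoint pairs of vertices can be joined by disjoint paths \cite{TW05}. A graph of Euler genus at most $g$ and radius at most $2$ has treewidth bounded in terms of $g$ \cite{Epp00}.

\subsection{Equivalence up to Bounded Congestion}

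\begin{definition}[Model, Equivalence]
A \emph{$c$-model} of a graph $A$ in a graph $B$ is a family $(Z_v)_{v\in V(A)}$ of connected subsets of $V(B)$, the \emph{branch sets}, of congestion at most $c$, such that $Z_u$ and $Z_v$ touch for every edge $uv$ of $A$. It is \emph{rooted} if $v\in Z_v$ for all $v\in V(A)\cap V(B)$. For graphs with the same vertex set, $A\preceq_c B$ means that $A$ has a rooted $c$-model in $B$, and $A\approx_c B$ means that $A\preceq_c B$ and $B\preceq_c A$.
\end{definition}

When we describe a rooted model, every vertex that we do not mention has the branch set $\{v\}$. Edges common to both graphs never need checking.

\begin{proposition}\label{propBasic}
\begin{enumerate}[label=(\roman*)]
\item A $c$-model of $A$ in $B$ and a $c'$-model of $B$ in $C$ compose to a $cc'$-model of $A$ in $C$. A vertex that lies in its own branch set in both models does so in the composition.
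\item If $A_i\approx_c B_i$ for all $i$, and no vertex lies in more than $d$ of the $A_i$, then $\bigcup A_i\approx_{cd}\bigcup B_i$.
\item If $A$ has a $c$-model in $B$, then $\tw(A)+1\le c\,(\tw(B)+1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i) take $\bigcup_{u\in Z_v}Z'_u$. For (ii) unite all branch sets of $v$. For (iii) replace each bag $X$ of $B$ by $\{v: Z_v\cap X\neq\emptyset\}$.
\end{proof}

Let $\cT$ be the class of forests or the class of planar graphs. Both are closed under subgraphs, disjoint unions and gluing two graphs at one vertex. A graph $G$ is \emph{$c$-tame} if $G\approx_c P$ for some $P\in\cT$. Equivalent graphs have the same components, so a graph is $c$-tame if and only if its components are.

Throughout, \emph{bounded} means bounded by a function of the numerical parameters of the statement being proved. We write $\preceq$, $\approx$ and \emph{tame} when the constant is bounded.

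\subsection{Monadic Second Order Logic and Planar Decompositions}

As in \cite{JB15}, MSOL quantifies over vertices, edges and sets of these, and CMSOL can also test cardinalities modulo constants. An \emph{MSOL transduction} guesses a fixed number of sets, tests a sentence, and defines its output by formulas on a fixed number of copies of the input. Transductions are closed under composition. For every (C)MSOL sentence $\psi$, the inputs that have an output satisfying $\psi$ form a (C)MSOL-definable class. This is the Backwards Translation Theorem; see \cite[Chapter 7]{CE12} for both facts.

A model in $B$ can be written down as a labeling of $B$, much like the guidance systems of \cite{BP16}. Fix $c$ and $d$. A \emph{slot} over $x\in V(B)$ is a pair $(x,s)$ with $1\le s\le c$. Suppose $B$ is given with a proper $(d+1)$-coloring, a set of \emph{links}, and a set of \emph{$i$-arcs} for each $1\le i\le d$. Each link or arc is an ordered pair of slots over equal or adjacent vertices. Since the coloring distinguishes the ends of an edge, these data amount to vertex and edge labels from a fixed finite alphabet. A slot \emph{belongs to} $v$ if a chain of links, in either direction, joins it to $(v,1)$. We write $v\to_i w$ if an $i$-arc leads from a slot belonging to $v$ to a slot belonging to $w$.

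\begin{definition}[Code]
Such a labeled graph $B$ is a \emph{$(c,d)$-code} if no slot belongs to two vertices, each $\to_i$ is a partial function without fixed points, and the pairs $\{v,w\}$ with $v\to_i w$ are distinct for distinct $(v,i)$. These pairs are the edges of a graph $\dec(B)$ on $V(B)$. If $B$ is planar, we call it a \emph{planar decomposition} of $\dec(B)$ with parameters $(c,d)$.
\end{definition}

\begin{lemma}\label{lemCode}
The $(c,d)$-codes form an MSOL-definable class, and $\dec$ is an MSOL transduction that guesses nothing. If $A\preceq_c B$ and both graphs are $d$-degenerate, then some labeling makes $B$ a $(c,d)$-code of $A$.
\end{lemma}
\begin{proof}
The predicates are given in Appendix~\ref{appMSOL}. For the last claim, assign different slots over $x$ to the vertices $v$ with $x\in Z_v$, giving $(x,1)$ to $x$ itself. Link any two slots that are assigned to the same vertex and lie over adjacent vertices. Orient $A$ with outdegree at most $d$. If $vw$ is the $i$-th edge leaving $v$, then $Z_v$ and $Z_w$ touch, so we can add an $i$-arc from a slot of $v$ to a slot of $w$.
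\end{proof}

\begin{definition}[Recognizability over Planar Graphs]
A graph property $\Pi$ is \emph{recognizable over planar graphs} if for all $c$ and $d$ there is a CMSOL sentence that holds in a planar $(c,d)$-code $B$ if and only if $\dec(B)$ has $\Pi$.
\end{definition}

A code on a forest is essentially a tree decomposition of bounded width, and on labeled forests CMSOL has the power of tree automata \cite{Cou90}. So with forests in place of planar graphs, this definition gives the usual recognizability for bounded treewidth.

\section{The Main Result}\label{secMain}

Sections~\ref{secApex} and~\ref{secSum} apply to both choices of $\cT$. From Section~\ref{secSurf} on, $\cT$ is the class of planar graphs.

\subsection{Apices and Path Decompositions}\label{secApex}

\begin{lemma}\label{lemApex}
Let $X$ be a set of at most $k$ vertices of $G$. If $G-X$ is $c$-tame, then $G$ is $(c+k)$-tame. If $G$ is $c$-tame, then $G-X$ is tame.
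\end{lemma}
\begin{proof}
For the first claim we may assume $X=\{a\}$. Let $G-a\approx_c P\in\cT$. Add $a$ to $P$, together with one edge of $G$ from $a$ to each component of $G-a$ adjacent to $a$. The result $P'$ lies in $\cT$, and $P'\preceq_c G$. Taking the whole component of $a$ as $Z_a$ gives $G\preceq_{c+1}P'$.

For the second claim let $(Z_v)$ witness $G\preceq_c P$ and let $(Z'_v)$ witness $P\preceq_c G$. Put
\[ Y=\{v: Z'_v\cap X\ne\emptyset\},\qquad Y'=\{v: Z_v\cap Y\neq\emptyset\}. \]
Then $X\subseteq Y\subseteq Y'$ and $|Y'|\le c^2k$. Let $Q$ be the graph on $V(G)\setminus X$ with the edges of $P-Y$ and the edges of $G-X$ that meet $Y'$. The sets $Z'_v$ for $v\notin Y$ show $Q\preceq_c G-X$. The sets $Z_v$ for $v\notin Y'$ show $G-X\preceq_c Q$. Since $Q-Y'\subseteq P$, the first claim shows that $Q$ is tame.
\end{proof}

\begin{lemma}\label{lemPath}
If $G$ has pathwidth less than $k$, then $G\approx F$ for a forest $F$.
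\end{lemma}
\begin{proof}
A path decomposition assigns an integer interval to each vertex, so that adjacent vertices have intersecting intervals and each integer lies in at most $k$ intervals. We use induction on $k$, the case $k=0$ being the empty graph. We may assume that $G$ is connected and that the union of its intervals is $[1,n]$.

For an interval $J\subseteq[1,n]$, let $G[J]$ be induced by the vertices whose intervals meet $J$. Restricting their intervals to $J$ gives a path decomposition of $G[J]$. A vertex set \emph{spans} $J$ if its intervals cover $J$. Observe:
\begin{quote}
($*$) A connected set that spans $J$ contains a connected subset of $G[J]$ that spans $J$.
\end{quote}
Indeed, take a shortest path in the set from an interval with a point $\le\min J$ to an interval with a point $\ge\max J$.

Call $J$ \emph{wide} if no single vertex spans $J$ and exactly one component of $G[J]$ does. If $J$ is not wide, then a vertex spans $J$ or, by ($*$), two components do. In both cases, after deleting at most one vertex, every component of $G[J]$ has pathwidth less than $k-1$.

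Cut $[1,n]$ from left to right into intervals $J_1,\dots,J_m$. Each time take the shortest wide interval starting at the current point, or all that remains if there is none. Then $J_1,\dots,J_{m-1}$ are wide, and each $J_j$ without its last point is empty or not wide. So $G_j=G[J_j]$ has at most $k+1$ vertices whose deletion leaves components of pathwidth less than $k-1$. By induction and Lemma~\ref{lemApex}, every subgraph of $G_j$ is equivalent to a forest. We may therefore assume $m\ge2$.

For $1\le j<m$ let $S_j=V(G_j)\cap V(G_{j+1})$, and let $S$ be the union of these sets. They are nonempty and have size at most $k$. They are disjoint, because no vertex spans a wide interval. Every component $D$ of $G-S$ lies in one $G_j$. Build a tree $F$ from
\begin{itemize}
\item a path on $S$ that lists $S_1$ first, then $S_2$, and so on, and
\item for each $D$, a tree equivalent to $G[D]$ and one edge of $G$ from $D$ to $S$.
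\end{itemize}
In both directions, the vertices of $D$ keep the branch sets they have inside $D$. Each $V(G_j)$ is connected in $F$, so the sets $Z_v=V(G_j)\cup V(G_{j+1})$ for $v\in S_j$ show $G\preceq F$.

For the converse, let $J$ be the union of those of $J_{j-1},J_j,J_{j+1}$ that exist, and let $Q_j$ be a component of $G[J]$ spanning $J$. We claim that $V(G_j)\subseteq Q_j$. Let $Q$ be a component of $G[J]$ that meets $G_j$. If $Q=V(G)$, then $Q=Q_j$. Otherwise $Q$ has a neighbor outside $G[J]$, so some interval of $Q$ leaves $J$. Then $Q$ spans an interval $J'\in\{J_{j-1},J_{j+1}\}$ other than $J_m$. As $J'$ is wide, ($*$) shows that $Q$ and $Q_j$ both contain the unique spanning component of $G[J']$. Hence $Q=Q_j$.

For $v\in S_j$ put $Z_v=Q_j$. This set contains $v$ and its predecessor on the path. Each vertex lies in at most four sets $Q_j$, so $F\preceq G$.
\end{proof}

\begin{lemma}\label{lemSkeleton}
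If $G\on S$ has pathwidth less than $k$ and every component of $G-S$ is $c$-tame, then $G$ is tame.
\end{lemma}
\begin{proof}
Obtain $G_1$ from $G$ by contracting each component $D$ of $G-S$ to a vertex $r_D\in D$. The set $N(D)$ is a clique of $G\on S$, so it lies in a bag. Hence $|N(D)|\le k$ and $G_1$ has pathwidth at most $k$. Let $G_2=G_1\cup\bigcup_D G[D]$. The sets $Z_{r_D}=D$ show $G_2\preceq_2 G$. The sets $Z_v=\{v\}\cup\bigcup\{D:v\in N(D)\}$ for $v\in S$ show $G\preceq_{k+1}G_2$. By Lemma~\ref{lemPath} and Proposition~\ref{propBasic}(ii), we can replace $G_1$ by a forest and each $G[D]$ by a member of $\cT$. The result lies in $\cT$.
\end{proof}

\subsection{Tree Decompositions of Bounded Adhesion}\label{secSum}

\begin{lemma}\label{lemSum}
Let $G$ have a tree decomposition of adhesion at most $k$ with $k$-degenerate torsos. Suppose that, for each node $t$, every graph that contains $G[X_t]$ and is contained in the torso of $t$ is $c$-tame. Then $G$ is tame.
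\end{lemma}
\begin{proof}
\textbf{I. Parts.} Root the decomposition, and let $D_t$ be the set of vertices that occur only in the subtree of $t$. We define a rooted forest of vertex sets, called \emph{parts}, each of which is a component of some $G[D_t]$. The roots are the components of $G$. For a part $C$, take the lowest $t$ such that $C$ is a component of $G[D_t]$. The \emph{margin} of $C$ is $M_C=C\cap X_t$, which is nonempty by the choice of $t$. The \emph{children} of $C$ are the components of $G[C\setminus M_C]$. Each is a component of $G[D_{t'}]$ for a child $t'$ of $t$, and its neighborhood lies in $X_t\cap X_{t'}$.

The margins partition $V(G)$. Every part has at most $k$ neighbors, and they lie in margins of its proper ancestors. In particular, incomparable parts do not touch.

Fix $r_C\in M_C$ for every part. Let $R_C$ arise from $G[C]$ by contracting each child $B$ to $r_B$. We show that $R_C$ is tame. The graph $A=G[C]\on{M_C}$ is a subgraph of the torso of $t$, and it is a component of $(G[X_t]\cup A)-N(C)$. So $A$ is tame by Lemma~\ref{lemApex}. Take a degeneracy order of $A$. For each child $B$, attach $r_B$ by a pendant edge to the last vertex of the clique $N(B)\cap M_C$ (compare \cite{WT07}). The resulting graph $A'$ is tame. For $v\in M_C$, the sets $\{v\}\cup\{r_B:v\in N(B)\}$ show $A'\preceq_{k+1}R_C$. The sets consisting of $v$ and its later neighbors in $A$ show $R_C\preceq_{k+1}A'$.

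\medskip\noindent
\textbf{II. Groups.} For a part $C$ and distinct $u,v\in N(C)$, let $K(C,u,v)$ be $G[C\cup\{u,v\}]$ without the edge $uv$. Let $\cG(C,u,v)$ be the set of parts contained in $C$ that meet every $u$--$v$ path of this graph. These parts form a subtree with top $C$. A \emph{group} with \emph{top} $C$ is a set of the form $\{C\}$ or $\cG(C,u,v)$. Its \emph{exits} are the children of its members that are not members themselves. A \emph{guide} for $C$ is a connected set $Y_C\subseteq C$ that contains $r_C$ and has a neighbor of every vertex of $N(C)$.

\begin{proposition}\label{propGuides}
The parts can be partitioned into groups whose tops have guides of bounded congestion.
\end{proposition}
\begin{proof}
We use the halving argument of \cite{BP16}. Let $\lambda=2k^3+k$. We prove the following by induction on $|C|$. Given a list of at most $\lambda$ pairs of distinct vertices of $N(C)$, there are
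\begin{itemize}
\item a partition of the parts contained in $C$ into groups, with guides for their tops, and
\item for each listed pair, a connected subset of $C$ adjacent to both its vertices,
\end{itemize}
such that the guides and these subsets together have congestion at most $\lambda+1$.

Let $n$ be the length of the list. If $n=0$, take the group $\{C\}$. Otherwise take $\cG(C,u,v)$, where $\{u,v\}$ is a most frequent pair. It occurs $\mu\ge n/k^2$ times. Contract each exit $B$ to $r_B$.

If $n>0$, no $r_B$ separates $u$ from $v$ in the contracted graph $K(C,u,v)$. Double all vertices other than $u$, $v$ and the $r_B$, and apply Menger's theorem. This gives two $u$--$v$ paths that share no $r_B$. Distribute the $\mu$ copies of $\{u,v\}$ evenly over them. Join every other listed pair by an arbitrary path through the contracted $C$. Also choose a path through the contracted $C$ from $r_C$ to each vertex of $N(C)$.

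Each passage of a path through $r_B$ uses two distinct vertices of $N(B)$, and we put this pair on the list of $B$. That list has length at most $n-\lfloor\mu/2\rfloor+k$, with $\mu=0$ if $n=0$. This is at most $\lambda$, since either $n\le\lambda-k$ or $\mu>2k$. Apply induction to each exit, and replace each passage by the connected set obtained for it. The paths from $r_C$, without their ends in $N(C)$, together with $r_C$ form $Y_C$. The congestion is at most $n+1$ on the margins of the group, and at most $\lambda+1$ inside the exits by induction.
\end{proof}

Fix such a partition. For a group $\cG$ with top $C$, let $R_\cG$ arise from $G[C]$ by contracting each exit $B$ to $r_B$. Let $G^\circ$ be the union of all $R_\cG$. It has vertex set $V(G)$, and the graphs $R_\cG$ are glued along a forest at the single vertices $r_B$.

The sets $Z_{r_C}=Y_C$ for all tops $C$ show $G^\circ\preceq G$. Conversely, let $Z_v$ consist of $v$ and the vertices of all $R_\cG$ such that $v\in N(C)$ for the top $C$ of $\cG$. The congestion is at most $2k+1$. To see that $Z_v$ is connected in $G^\circ$, let $v\in N(B)$, where $B$ is an exit of a group $\cG$ with top $C$. Either $v\in C$ and $v$ is adjacent to $r_B$ in $R_\cG$, or $v\in N(C)$ and $Z_v$ includes $R_\cG$, which contains $r_B$. Finally, if an edge of $G$ joins margins of different groups, then its lower end lies in the branch set of its upper end. Thus $G\approx G^\circ$. By Proposition~\ref{propBasic}(ii), it remains to show that each $R_\cG$ is tame.

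\medskip\noindent
\textbf{III. A single group.} The group $\{C\}$ was treated in I. Let $\cG=\cG(C,u,v)$ and $K=K(C,u,v)$, and put
\[ S=C\cap\bigcup_{C'\in\cG}N(C'). \]
This set lies in margins of non-minimal members of $\cG$. So it avoids the exits and the minimal members, and $R_\cG\on S=G[C]\on S$.

\begin{proposition}\label{propPW}
$G[C]\on S$ has pathwidth less than $8k$.
\end{proposition}
\begin{proof}
Contract the minimal members of $\cG$ in $K$. Each then lies on every $u$--$v$ path, and we number them $L_1,\dots,L_m$ along one such path. No component of $K-\bigcup L_i$ is adjacent to both $L_i$ and $L_j$ with $j\ge i+2$, as this would bypass $L_{i+1}$. Let $J_i$ be the union of the components whose first adjacent minimal member is $L_i$. Let $\cG_i$ be the subtree of members containing $L_i$ or $L_{i+1}$; terms with index $m+1$ are omitted.

Suppose $C'\in\cG$ and $x\in J_i\cap(C'\cup N(C'))$. The connected set $C'\cup\{x\}$ contains a path from $x$ to a minimal member, and the first one it reaches is $L_i$ or $L_{i+1}$. Hence $C'\in\cG_i$.

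For $C'\in\cG_i$, let $\beta_i(C')$ consist of the vertices of $S\cap J_i$ that lie in $N(C')$ or in $N(C'')$ for a child $C''\in\cG_i$ of $C'$. Then $|\beta_i(C')|\le3k$. A vertex $x\in S\cap J_i$ lies in the bags of the members that have $x$ as a neighbor and of the member whose margin contains $x$. These members form a subtree.

Let $xy$ be an edge of $G[C]\on S$, witnessed by a path $Q$. If $Q$ meets some $L_j$, then $x,y\in N(L_j)$. Otherwise $Q$ lies in some $J_i$. Let $C'$ be minimal among the members of $\cG$ that meet $Q$, so $C'\in\cG_i$. We show that $x\in\beta_i(C')$; the same then holds for $y$.
\begin{itemize}
\item If $x\notin C'$, then $x\in N(C')$, because $Q$ has no inner vertex in $S$.
\item If $x\in C'$, then $x\in M_{C'}$ by minimality. Since $x\in S$, it is a neighbor of a child of $C'$ in $\cG$, and that child lies in $\cG_i$.
\end{itemize}

The tree $\cG_i$ has at most one node of degree greater than two. Add the bag of this node to all others and concatenate the remaining paths. This gives a path decomposition with bags of size at most $6k$. Add $S\cap(N(L_i)\cup N(L_{i+1}))$ to each of its bags, and concatenate the results for $i=1,\dots,m$. A vertex of $J_i$ is adjacent to no minimal member other than $L_i$ and $L_{i+1}$, so its bags are consecutive. We obtain a path decomposition of $G[C]\on S$ with bags of size at most $8k$.
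\end{proof}

Let $D$ be a component of $R_\cG-S$, and let $C'$ be minimal among the members of $\cG$ that meet $D$. Since $D$ avoids $S$, it lies in $C'$ and touches no child of $C'$ in $\cG$. So $D$ induces the same graph in $R_\cG$ and in $R_{C'}$. Its neighbors in $R_{C'}$ form a clique of $R_\cG\on S$, so there are at most $8k$ of them. Thus $D$ is a component of $R_{C'}$ minus at most $8k$ vertices, and it is tame by I and Lemma~\ref{lemApex}. By Lemma~\ref{lemSkeleton}, $R_\cG$ is tame.
\end{proof}

Graphs with a bounded number of vertices are tame. Taking forests for $\cT$, we therefore obtain a combinatorial form of the theorem of \cite{BP16}.

\begin{corollary}\label{corTW}
If $G$ has treewidth at most $k$, then $G\approx F$ for a forest $F$.
\end{corollary}

\subsection{Graphs on Surfaces}\label{secSurf}

We cut the surface along a shortest non-separating curve and show that the severed connections can be rerouted in what remains. The routing comes from the next lemma. Its search for two densely intersecting families of paths follows an idea of Reed and Wood \cite{RW12}.

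\begin{lemma}\label{lemLink}
Let $\ell\ge40m^5$, and let $A$ be a set of $2\ell$ vertices of a graph $G$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every separation $(U,U')$ satisfies $\min(|A\cap U|,|A\cap U'|)\le10\,|U\cap U'|$.
\item For some distinct $a_1,\dots,a_\ell\in A$, adding a new path $b_1\dots b_\ell$ and the edges $a_ib_i$ gives a graph without a $K_m$ minor.
\end{enumerate}
Then any disjoint pairs of vertices of $A$ can be joined by paths whose congestion is bounded in terms of $m$ alone.
\end{lemma}
\begin{proof}
Any two subsets of $A$ of equal size can be matched bijectively by paths of congestion at most $10$. To see this, give the vertices capacity $10$, and attach a source and a sink to the two subsets by arcs of capacity $1$. By (i), no cut is smaller than the size of the subsets, so an integral flow gives the paths.

Let $n=\lfloor\ell/m\rfloor$, and take disjoint segments $A_1,\dots,A_m$ of $n$ consecutive vertices $a_i$. For $i<j$ let $\mathcal P_{ij}$ be $n$ such paths matching $A_i$ to $A_j$. Choose one path from each family, independently and uniformly. If the chosen paths were disjoint, they would form a $K_m$ minor together with the corresponding segments of $b_1\dots b_\ell$. So some two of them always intersect. By the union bound, there are two families with at least $n^2/m^4$ intersecting pairs.

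The bipartite intersection graph of these two families has average degree at least $n/m^4$. Hence it has a $10s$-connected, and thus $s$-linked, subgraph $I$, where
\[ s=\lfloor n/(40m^4)\rfloor\ge\ell/(160m^5). \]
At least $2s$ paths of the first family are vertices of $I$, and their initial vertices are distinct members of $A$.

Now take at most $s$ disjoint pairs in $A$. Match their vertices to such initial vertices with congestion $10$, and link the corresponding pairs of vertices of $I$ disjointly in $I$. This joins the given pairs in $G$ with congestion at most $30$. Repeating this at most $160m^5$ times joins all pairs.
\end{proof}

Let a connected graph $G$ with at least one edge be cellularly embedded in a surface of Euler genus $g$. Its \emph{radial graph} $R$ has a vertex for every vertex and every face of $G$, and an edge for every corner. The faces of $R$ are quadrilaterals, one around each edge of $G$. We add edge sets of $R$ modulo $2$ and call a set \emph{even} if all its degrees are even. The sum of the quadrilaterals of a set $F\subseteq E(G)$ consists of the corners between an edge in $F$ and an edge outside $F$. Such sums are \emph{trivial}. The even sets modulo the trivial ones form the first homology group over $\mathbb Z_2$, which has dimension $g$. A cycle of $R$ is trivial exactly when it separates the surface. See \cite{MT01} for background on embeddings.

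\begin{lemma}\label{lemSurface}
Every graph of Euler genus at most $g$ is tame.
\end{lemma}
\begin{proof}
We use induction on $g$. Let $G$ be connected and of Euler genus exactly $g\ge1$. An embedding in a surface $\Sigma$ of this genus is cellular. Let $\gamma$ be a shortest nontrivial cycle of $R$, of length $2\ell$, and let $X$ be the set of its $\ell$ vertices in $G$. Every nontrivial even set contains a nontrivial cycle. So it has at least $2\ell$ edges and meets at least $\ell$ vertices of $G$.

Cut $\Sigma$ along $\gamma$. The result $\Sigma'$ is connected, and its boundary $\Gamma$ is one cycle of length $4\ell$ or two cycles of length $2\ell$. Capping $\Gamma$ gives a surface of smaller Euler genus. Let $G'$ and $R'$ be the graphs obtained from $G$ and $R$ by the cut. Each $x\in X$ now has two copies, which we call $x$ and $x'$. Let $X'=\{x':x\in X\}$ and $A=X\cup X'$.

Choose $m\ge 2$ such that $K_m$ has Euler genus greater than $g$. If $\ell<40m^5$, then induction applied to $G-X\subseteq G'$ and Lemma~\ref{lemApex} finish the proof. So assume $\ell\ge40m^5$.

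\begin{proposition}\label{propGeodesic}
If a walk $Q$ of length $q<\ell$ in $R'$ joins two vertices of $\Gamma$, then their distance in $\Gamma$ is at most $q$.
\end{proposition}
\begin{proof}
Project $Q$ to $\Sigma$. Its ends divide $\gamma$ into arcs $\alpha$ and $\alpha'$, where $\alpha$ has length at most $\ell$, possibly $0$. The closed walk $Q+\alpha$ is shorter than $\gamma$, so it is trivial. Hence $Q+\alpha'$ is nontrivial, which gives $q+2\ell-|\alpha|\ge2\ell$, that is, $|\alpha|\le q$.

Lift $\alpha$ to $\Gamma$, starting from the last vertex of $Q$. The lift ends at the first vertex of $Q$ or at its other copy. Two copies of $\Sigma'$, glued crosswise along $\Gamma$, form a double cover of $\Sigma$, and trivial closed walks lift to closed walks in it. This excludes the other copy.
\end{proof}

\begin{proposition}\label{propWellLinked}
$G'$ and $A$ satisfy condition (i) of Lemma~\ref{lemLink}.
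\end{proposition}
\begin{proof}
Let $S=U\cap U'$ and $s=|S|$. We may assume $s<\ell/5$, since $|A|=2\ell$. Color an edge of $G'$ red if both its ends lie in $U$, and blue otherwise. Give each quadrilateral the color of its edge, and each edge of $\Gamma$ the color of its quadrilateral. Let $\rho$ be the set of red edges of $\Gamma$, and let $\beta$ be the set of edges of $R'$ between a red and a blue quadrilateral. Then $\beta+\rho$ is the boundary of the red region, so it is even. Every edge of $\beta$ has an end in $S$.

Let a component $\beta_i$ of $\beta$ contain $s_i$ vertices of $S$. Its diameter is at most $2s_i$. Its vertices of odd degree lie on $\Gamma$ and are even in number. By Proposition~\ref{propGeodesic}, they lie on a subpath of $\Gamma$ of length at most $4s_i$. This subpath contains an edge set with the same vertices of odd degree. Summing over $i$ gives a set $J\subseteq E(\Gamma)$ such that $|J|\le4s$ and $\beta+J$ is even.

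Then $\rho+J$ is even too, so it is a union of components of $\Gamma$. Suppose it is exactly one of two components. It then projects to $\gamma$, while $\beta+\rho$ projects to a trivial set. So $\beta+J$ projects to a nontrivial set that meets at most $5s<\ell$ vertices of $G$, a contradiction.

Hence at most $4s$ edges of $\Gamma$ are red, or at most $4s$ are blue. Both edges of $\Gamma$ at a vertex of $A\cap(U\setminus S)$ are red, so in the first case $|A\cap U|\le3s$. In the second case $|A\cap U'|\le3s$ for the same reason.
\end{proof}

Condition (ii) of Lemma~\ref{lemLink} also holds, since the new path can be drawn in a cap. So $G'$ has $x'$--$x$ paths $Q_x$, for $x\in X$, of congestion at most some bounded $c$. Let $G^+$ be $G'$ with all edges $xx'$ added. The sets $Z_{x'}=V(Q_x)$ show $G^+\approx G'$. Contracting the new edges of $G^+$ gives $G$.

It remains to remove the vertices of $X'$ from $G'$. An edge of $G'$ gives a walk of length two in $R'$. By Proposition~\ref{propGeodesic}, the graph $G'[X']$ therefore has maximum degree at most $2$, and every vertex of $G'$ has at most $5$ neighbors in $X'$. Every component of $G'[X']$ has a neighbor outside $X'$, because the paths $Q_x$ leave $X'$. So does every path of $2c+3$ vertices in $G'[X']$, as otherwise the paths $Q_x$ of its $2c+1$ inner vertices would all pass through its two ends. Hence a breadth-first forest of $G'$ grown from $V(G)$ has trees of bounded size. Contract each tree to its root to obtain a graph $G''$ on $V(G)$.

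If a graph arises by contracting connected sets of size at most $b$, each to one of its own vertices, then it has a rooted $1$-model in the original graph, and the original graph has a rooted $b$-model in it. Composing models along $G$, $G^+$, $G'$, $G''$ in both directions gives $G\approx G''$. Since $G''$ is a minor of $G'$, it has Euler genus less than $g$ and is tame by induction.
\end{proof}

\subsection{Vortices}

We would like to route a vortex along the face that contains it. There are two obstacles. First, a strand of the vortex may run beside the face without being attached to it. The next lemma deals with this.

\begin{lemma}\label{lemRetract}
Let $W$ have treewidth at most $k$ and a rooted $c$-model in a graph $K$. Then $K\cup W\approx K\cup F$, where $F$ is a forest on $V(W)$ each of whose components has at most one vertex in $K$.
\end{lemma}
\begin{proof}
Let $A=V(W)\cap V(K)$. By Proposition~\ref{propBasic}(i) and (ii), we may replace $W$ by any equivalent graph, and it will still have a rooted model of bounded congestion in $K$. So by Corollary~\ref{corTW} we may assume that $W$ is a forest.

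Vertices that are not in $A$ and lie on no path between two vertices of $A$ form pendant trees and separate components. By Proposition~\ref{propBasic}(ii), they can be set aside and restored at the end. Root each remaining tree at a vertex of $A$. All leaves now lie in $A$.

Call a vertex \emph{essential} if it lies in $A$ or has at least two children. For an essential non-root $u$, let $p$ be its nearest essential proper ancestor. If the path from $u$ to $p$ has inner vertices, replace its top edge $wp$ by $up$. The new forest is equivalent to the old one: the path without $p$ serves as $Z_u$ in one direction and as $Z_w$ in the other. The inner vertices now form pendant paths, which we set aside as well. Thus we may assume that every vertex outside $A$ has at least two children. Order the children of each vertex.

For $u\notin A$, let $Q_u$ be the path that goes from $u$ to its first child and then always to the second child, until it first reaches a vertex $a(u)\in A$. For $u\in A$ let $Q_u=\{u\}$. These paths have congestion at most $2$. Let $F$ have the edges $u\,a(u)$ for $u\notin A$. The paths $Q_u$ show $K\cup F\preceq_2K\cup W$. If $(Z_w)$ is the model of $W$ in $K$, then the sets $\{u\}\cup\bigcup_{w\in Q_u}Z_w$ for $u\in V(W)$ show $K\cup W\preceq K\cup F$.
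\end{proof}

The second obstacle is that the face may pass through one vertex many times. We expand such vertices into trees, as is done for a different purpose in \cite{JB15}, but only where the new edges are bridges.

\begin{lemma}\label{lemVortex}
Every $k$-almost embeddable graph $G$ is tame.
\end{lemma}
\begin{proof}
\textbf{I. A single vortex.} By Lemma~\ref{lemApex} we may assume that there are no apices. Put a new vertex in each disc, adjacent to the vertices on its boundary. Using at most $k$ handles, merge these new vertices into one vertex $z$ and concatenate their cyclic orders. Concatenate the path decompositions accordingly. For each vortex vertex outside $G_0$, repeat a bag containing it, and add the vertex to $G_0$ as a new neighbor of $z$ at that position.

Now $G=G_0\cup W$, where $V(G_0)=V(G)$ and $V(W)=\{a_1,\dots,a_n\}$. The graph $W$ has a path decomposition $B_1,\dots,B_n$ with $a_i\in B_i$ and $|B_i|\le k+1$. The graph $G_0+z$ is embedded with Euler genus at most $3k$, and the edges at $z$ are $za_1,\dots,za_n$ in this cyclic order. Components of $G_0+z$ that avoid $z$ are components of $G$, and they are tame by Lemma~\ref{lemSurface}. We discard them and assume $n\ge1$.

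\medskip\noindent
\textbf{II. Expanding vertices.} While $G_0$ is disconnected, add an edge $a_ia_{i+1}$ between different components, drawn alongside $a_iza_{i+1}$. Call these edges \emph{auxiliary}, and call the resulting connected graph $G^*$. The auxiliary edges are bridges of $G^*$. Replace the faces of $G^*+z$ by discs, so that the embedding is cellular and has Euler genus $g\le3k$. A \emph{$z$-face} is a face incident with $z$, and a \emph{$z$-corner} is a corner of a $z$-face at a vertex of $G^*$.

Suppose that a vertex $x$ has more than $3\cdot2^g$ $z$-corners. Fix one corner at $z$ in every $z$-face. Each $z$-corner at $x$ then determines a path of length two from $z$ to $x$ in the radial graph. These paths fall into at most $2^g$ homology classes. So there are four $z$-corners $\kappa_1,\dots,\kappa_4$ at $x$, in this cyclic order, in one class. The sum of the paths of $\kappa_1$ and $\kappa_3$ is a trivial cycle, hence a separating curve, and it meets $G^*$ only in $x$.

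Split $x$ at $\kappa_1$ and $\kappa_3$ into two vertices joined by a new auxiliary edge. Only this edge of $G^*$ crosses the curve, so it is a bridge of $G^*$. Earlier bridges remain bridges. Because of $\kappa_2$ and $\kappa_4$, both new vertices have fewer $z$-corners than $x$, and the counts at other vertices do not change. Hence the process terminates.

In the final graph $G^*$, every vertex has at most $3\cdot2^g$ $z$-corners. Each $v\in V(G)$ has become a set $T_v$ of copies, spanning a tree of auxiliary edges. Let $a_i^*$ be the copy of $a_i$ adjacent to $z$, and let $U$ be the set of vertices of $G^*$ on $z$-faces. Both ends of every auxiliary edge lie in $U$.

\medskip\noindent
\textbf{III. Routing the vortex.} Call $i<n$ \emph{regular} if the face between $za_i^*$ and $za_{i+1}^*$ has no other corner at $z$. Its boundary then gives a walk $P_i$ in $G^*[U]$ from $a_i^*$ to $a_{i+1}^*$. These walks have congestion at most $3\cdot2^g$.

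At most $2g$ indices are not regular. Indeed, the even sets consisting of corners at $z$ form a space whose dimension is at least half the number of such indices. No nonempty set in this space is trivial. For if $F\subseteq E(G^*+z)$ has boundary corners only at $z$, then, as $G^*$ is connected, $F$ contains all edges or none.

Call $v$ \emph{exceptional} if $v\in B_i\cap B_{i+1}$ for some $i$ that is not regular, and then put $Z_v=V(G^*)$. There are boundedly many such vertices. For every other $v\in V(G)$ put
\[ Z_v=T_v\cup\{a_i^*:v\in B_i\}\cup\bigcup\{V(P_i):v\in B_i\cap B_{i+1}\}. \]
These sets are connected in $G^*$ and have bounded congestion. For an edge $uv$ of $W$, the sets $Z_u$ and $Z_v$ share some $a_i^*$.

Let $\Lambda$ be the intersection graph of the nonempty sets $Z_v\cap U$. It has bounded treewidth, for the following reason. If $v$ is not exceptional and $Z_v$ meets $U$, then $Z_v\subseteq U$. So $\Lambda$ without the exceptional vertices has a model of bounded congestion in $G^*[U]$. Adding $z$ and a vertex in each $z$-face extends $G^*[U]$ to a graph of radius at most $2$ and Euler genus at most $g$. Now apply \cite{Epp00} and Proposition~\ref{propBasic}(iii).

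\medskip\noindent
\textbf{IV. Decomposing along the bridges.} The components $K$ of $G^*$ minus the auxiliary edges are the nodes of a tree, whose edges are the auxiliary edges. The bags $X_K=\{v:Z_v\cap V(K)\neq\emptyset\}$ form a tree decomposition of $G$. The adhesion set of an auxiliary edge consists of the vertices $v$ for which $Z_v$ contains both its ends, so the adhesion is bounded. Each $K$ contains at most one copy of each vertex, and we regard it as a subgraph of $G_0[X_K]$.

Let $A$ be a graph between $G[X_K]$ and the torso of $K$, and let $uv$ be an edge of $A$ outside $K$. We claim that $Z_u$ and $Z_v$ share a vertex of $V(K)\cap U$. This is clear if $u$ and $v$ lie in a common adhesion set at $K$. Otherwise $uv$ is an edge of $G$, and $Z_u$ and $Z_v$ do not both meet any component other than $K$, since they would then use the same auxiliary edge at $K$. So $uv$ is not an edge of $G_0$. It is thus an edge of $W$, and the shared vertex $a_i^*$ lies in $K$.

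Every vertex of $X_K\setminus V(K)$ lies in $V(W)\subseteq V(\Lambda)$. Hence $A=K\cup W'$ for a subgraph $W'$ of $\Lambda$ whose edges are the edges of $A$ outside $K$. The sets $Z_v\cap V(K)$ are connected, because $K$ is attached to the rest of $G^*$ by bridges. They form a rooted model of $W'$ in $K$. By Lemma~\ref{lemRetract}, $A$ is equivalent to $K$ with pendant trees and tree components added. That graph has Euler genus at most $g$, so $A$ is tame by Lemma~\ref{lemSurface}. Moreover $A$ has bounded degeneracy, being the union of a graph of bounded genus and a graph of bounded treewidth. Lemma~\ref{lemSum} now shows that $G$ is tame.
\end{proof}

\subsection{The Structure Theorem and Its Implications for Definability}

\begin{theorem}\label{thmStructure}
For every graph $H$ there is a constant $c$ such that every $H$-minor-free graph $G$ satisfies $G\approx_cP$ for some planar graph $P$ on $V(G)$.
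\end{theorem}
\begin{proof}
Take the decomposition of Theorem~\ref{thmGMST}. Its torsos have bounded degeneracy, and its adhesion is bounded because adhesion sets are cliques of torsos. Every spanning subgraph of a torso is $k$-almost embeddable, and hence tame by Lemma~\ref{lemVortex}. Apply Lemma~\ref{lemSum}.
\end{proof}

\begin{corollary}
A subgraph-closed class excludes a minor if and only if there is a $c$ such that each of its graphs is $\approx_c$-equivalent to a planar graph.
\end{corollary}
\begin{proof}
One direction is Theorem~\ref{thmStructure}. A subgraph-closed class that excludes no minor contains a subdivision of every cubic graph. Let $G$ be a subdivision of a cubic expander with $n$ vertices, so that $\tw(G)=\Omega(n)$ \cite{GM09}. Suppose $G\approx_cP$ with $P$ planar. By Proposition~\ref{propBasic}(iii) we have $\tw(P)=\Omega(n)$, so $P$ has an $\Omega(n)\times\Omega(n)$ grid minor \cite{RST94}. It therefore has $\Omega(n^2)$ disjoint subgraphs of treewidth at least $2c$.

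At most $cn$ vertices of $P$ have a branch set containing a vertex of degree $3$ of $G$. The rest of $P$ has a $c$-model in a forest, and so has treewidth less than $2c$. For large $n$ this is a contradiction.
\end{proof}

\begin{theorem}\label{thmEncode}
For every graph $H$ there are constants $c,d$ and an MSOL transduction with the following properties. Every output on a graph $G$ is a planar decomposition of $G$ with parameters $(c,d)$ and vertex set $V(G)$. Every $H$-minor-free graph has an output.
\end{theorem}
\begin{proof}
Take $c$ from Theorem~\ref{thmStructure}, and take $d\ge5$ such that $H$-minor-free graphs are $d$-degenerate. The transduction guesses a labeling that makes $G$ a $(c,d)$-code and decodes it to a graph $P$ on $V(G)$, keeping the edges of $G$ as well. It checks that $P$ has no $K_5$ or $K_{3,3}$ minor. It then guesses a labeling that makes $P$ a $(c,d)$-code, and checks that this code describes exactly the edges of $G$. Finally it outputs the labeled graph $P$.

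All steps are MSOL transductions by Lemma~\ref{lemCode}, and the checks make every output correct. If $G$ is $H$-minor-free, take $P$ from Theorem~\ref{thmStructure}. By Lemma~\ref{lemCode}, the relation $P\preceq_cG$ provides the first labeling and $G\preceq_cP$ provides the second.
\end{proof}

\begin{remark}
Among classes closed under topological minors, only those that exclude a minor can be encoded in planar graphs by MSOL transductions. Any other such class contains all cubic graphs, of which there are $n^{\Omega(n)}$ isomorphism types on $n$ vertices for even $n$. A transduction has outputs of linear size, and there are only $2^{O(n)}$ isomorphism types of planar graphs of size $O(n)$ with labels from a fixed alphabet \cite{Tur84}.
\end{remark}

We arrive at the analogue of Courcelle's Conjecture for all proper minor-closed classes.

\begin{theorem}\label{thmMain}
Let $\Pi$ be a graph property all of whose members exclude a fixed minor $H$. Then $\Pi$ is CMSOL-definable if and only if it is recognizable over planar graphs.
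\end{theorem}
\begin{proof}
If $\Pi$ is definable, translate its sentence backwards along $\dec$. Conversely, let $\psi$ recognize $\Pi$ on planar codes with the parameters of Theorem~\ref{thmEncode}. A graph has $\Pi$ if and only if some output of that transduction satisfies $\psi$. This is CMSOL-definable by the Backwards Translation Theorem.
\end{proof}

\section{Conclusion}\label{secConc}

Up to bounded congestion, graphs that exclude a planar minor are forests, and graphs that exclude any minor are planar. In both cases the equivalence can be expressed in monadic second order logic. Questions of definability on a proper minor-closed class therefore reduce to labeled planar graphs with the same vertices, whatever the genus, vortices and apices of the class.

We have not optimized the constant in Theorem~\ref{thmStructure}. Our induction on the genus loses a factor in every step, and we do not know whether a bound polynomial in $|V(H)|$ holds. We also leave open whether the planar graph can be chosen as a subgraph of $G$, and whether a transduction can output the surfaces and vortices of Theorem~\ref{thmGMST} themselves.

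\appendix
\section{Monadic Second Order Predicates}\label{appMSOL}

Let $\mathrm{Link}_{s,t}(x,y)$ and $\mathrm{Arc}^i_{s,t}(x,y)$ state that $((x,s),(y,t))$ is a link or an $i$-arc, respectively. Both are first order conditions on the labels of $x$, $y$ and the edge between them. A set of slots is represented by $c$ vertex sets. The following predicates express that $(x,s)$ belongs to $v$, and that $v\to_iw$.
\begin{align*}
\mathrm{Closed}(Y_1,\dots,Y_c)&\Leftrightarrow\bigwedge_{s,t}\forall x\,\forall y\,\big(\mathrm{Link}_{s,t}(x,y)\to(x\in Y_s\leftrightarrow y\in Y_t)\big)\\
\mathrm{Own}_s(v,x)&\Leftrightarrow\forall Y_1\cdots\forall Y_c\,\big((v\in Y_1\wedge\mathrm{Closed}(Y_1,\dots,Y_c))\to x\in Y_s\big)\\
\mathrm{Out}_i(v,w)&\Leftrightarrow\bigvee_{s,t}\exists x\,\exists y\,\big(\mathrm{Own}_s(v,x)\wedge\mathrm{Arc}^i_{s,t}(x,y)\wedge\mathrm{Own}_t(w,y)\big)
\end{align*}
The conditions that define a code are first order in the labels, $\mathrm{Own}_s$ and $\mathrm{Out}_i$. The transduction $\dec$ uses $d+1$ copies of each vertex $v$. Copy $0$ is the output vertex $v$. For $i\ge1$, copy $i$ is kept if $\mathrm{Out}_i(v,w)$ holds for some $w$, and it is then the output edge with ends $v$ and $w$.

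\end{document}
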